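\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\En}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\out}{\operatorname{out}}

\title{Vizing's theorem for correspondence coloring\\ up to a polylogarithmic error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every simple graph with $n$ vertices and maximum degree $\Delta$ has correspondence chromatic index at most $\Delta+(\log n)^{O(1)}$. Unless $\Delta$ is polylogarithmic in $n$, this improves the bound $\Delta+o(\Delta)$ of Molloy and Postle and passes the square-root barrier of the nibble method. No consistency of the correspondences is assumed.
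\end{abstract}

\section{Introduction}

Edge coloring is one of the few coloring problems whose answer is known almost exactly: Vizing~\cite{vizing} proved that $\Delta+1$ colors suffice for every simple graph of maximum degree $\Delta$. He conjectured that the same is true when each edge has its own list of colors. Galvin~\cite{galvin} settled the bipartite case, and Kahn~\cite{kahn} showed that lists of size $\Delta+o(\Delta)$ always suffice. The error term was reduced by H\"aggkvist and Janssen~\cite{hj}, and then to $O(\Delta^{1/2}\log^4\Delta)$ by Molloy and Reed~\cite{mr}.

Dvo\v r\'ak and Postle~\cite{dp} introduced \emph{correspondence coloring}, in which the conflicts between two adjacent lists form an arbitrary matching. They showed that list coloring is the special case of \emph{consistent} correspondences, and that several classical bounds do not need consistency. It is natural to ask whether Vizing's bound is one of them. Let $\chi'_{DP}(G)$ be the correspondence chromatic number of the line graph of $G$. Bernshteyn and Kostochka~\cite{bk} proved that $\chi'_{DP}(G)\ge\Delta+1$ for every $\Delta$-regular graph with $\Delta\ge2$, so Galvin's theorem does not extend, and they asked whether $\Delta+2$ colors are ever needed. Molloy and Postle~\cite{mp} proved that $\chi'_{DP}(G)\le\Delta+o(\Delta)$, which is the best bound we know of. They also explained why they could not recover the error term of~\cite{mr}: one can no longer reserve colors at a vertex. We prove the following.

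\begin{theorem}\label{thm-main}
There is a constant $C$ such that every simple graph $G$ with $n\ge3$ vertices and maximum degree $\Delta$ satisfies $\chi'_{DP}(G)\le\Delta+(\log n)^C$.
\end{theorem}

For complete graphs, complete bipartite graphs, and all graphs with $\Delta\ge n^{\Omega(1)}$, the error is thus polylogarithmic in $\Delta$. Coloring the vertices first shows that two more colors suffice for correspondence total coloring.

Theorem~\ref{thm-main} does not settle the question of Bernshteyn and Kostochka. The error depends on $n$, so the theorem says nothing when $\Delta\le(\log n)^C$. Our constant $C$ is very large.

\subsection{Correspondence edge coloring}

All graphs are simple. It is convenient to regard the colors of different edges as different objects.

\begin{definition}
A \emph{$k$-correspondence assignment} for the edges of $G$ gives each edge its own set of $k$ \emph{colors}, and each pair of adjacent edges a matching between their colors. It is \emph{full} if all the matchings are perfect. For a vertex $v$, let $H_v$ be the graph formed by the colors of the edges at $v$ and the matchings between them. A \emph{coloring} chooses one color of each edge, so that the chosen colors are independent in every $H_v$.
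\end{definition}

Thus $\chi'_{DP}(G)$ is the least $k$ for which a coloring always exists. If a full assignment is consistent at $v$, then $H_v$ is a disjoint union of $k$ cliques. In general, $H_v$ is an arbitrary $k$-lift of a complete graph.

\subsection{The square-root barrier}

There are three difficulties. First, when a random procedure has colored all but a fraction $p$ of the edges, an edge has about $p^2\Delta$ colors left, so the procedure stalls at $p=\Delta^{-1/2}$. We therefore let the two ends of an edge progress at different speeds. Half of the vertices are finished in groups of geometrically decreasing size, while their neighbors still have many colors.

Second, random choices create imbalances of order $\sqrt\Delta$, for instance in the number of uses of a color in a dense part of the graph. We prevent this by maintaining an exact fractional solution, which we repair after each choice by a correction of least energy. Section~\ref{sec-round} shows that these corrections hardly change any single weight.

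Third, a fractional solution only describes those parts of $H_v$ that are nearly cliques. We isolate these parts in Section~\ref{sec-clusters}. The other colors have slack, since two of their neighbors can be used simultaneously, but they have it only on average. We move a little weight from the lucky outcomes to the unlucky ones, so that the slack is always present.

\subsection{Related methods}

Several ingredients are known. Weights that evolve as martingales are standard in the nibble method~\cite{book} and in online edge coloring~\cite{bsvw}. Following the two ends of an edge separately is taken from~\cite{kahn,mp}. Rounding by a random walk that preserves linear constraints is familiar from discrepancy theory~\cite{lm,bansal}, and our energy estimates are modeled on electrical networks. The decomposition into near-cliques and a sparse part follows Reed~\cite{reed}, and the gain from doubly blocked colors is an idea of Molloy and Reed~\cite{book}. The decreasing groups resemble iterative absorption~\cite{kko}.

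\subsection{Parameters and concentration}

From now on $n$ is large, $L=\log n$, $\zeta=1/L$, and
\[
\delta_1=L^{-20},\quad \delta_2=\delta_1^{10},\quad \delta_3=\delta_2^{10},\quad \Gamma=\delta_3^{-10},\quad \theta=\Gamma^{-10},\quad \varepsilon=\theta^{10},\quad K=\varepsilon^{-10},\quad s=\lceil K^{10}\rceil .
\]
We write $a\approx b$ for $a=(1\pm\theta)b$, and $g(X)=\sum_{u\in X}g(u)$ for a function $g$ and a set $X$.

Our random processes run in continuous time, for a total time $O(L^2)$. We use Freedman's inequality~\cite{freedman,dvz}: if a martingale $M$ starts at $0$ and has jumps of size at most $b$, then the probability that at some time $|M|\ge u$ while its predictable variation is at most $V$ is at most $2\exp(-u^2/(2V+bu))$. Applying this to dyadic values of $V$ gives the following.

\begin{observation}\label{obs-conc}
Consider a sum of jumps of size at most $b$, and let $A_t\le n^{O(1)}b$ be the compensator of the sum of their absolute values. With probability $1-n^{-\omega(1)}$, the sum always differs from its compensator by at most $L\sqrt{bA_t}+L^2b$. In particular,
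\begin{itemize}
\item[(a)] if $b\le\theta^8$ and $A_t\le1/\theta$, then the difference is at most $\theta^3$, and
\item[(b)] if the jumps are non-negative, then their sum is at most $2A_t+2L^2b$.
\end{itemize}
\end{observation}

We apply this to polynomially many sums, and we assume that its conclusion holds for all of them.

\section{Rounding a fractional matching}\label{sec-round}

A \emph{system} has a set of \emph{nodes}, divided into \emph{unit nodes} and \emph{counters}, and $n^{O(1)}$ \emph{items}. An item $i$ has a weight $x_i\ge0$ and contains at most three nodes (possibly none), at most one of which is a counter. Two unit nodes lie together in at most one item. The items containing a unit node have total weight $1$. A \emph{loop} at a unit node $u$ is an item whose only unit node is $u$, and $m_u$ is the total weight of these loops. For a counter $z$, let $m_z$ be the weight of the item $\{z\}$.

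Some items without counters become \emph{active} at prescribed times. An active item $e$ is \emph{picked} at rate $x_e$; sums over $e$ always range over the active items. A \emph{rule} supplies factors $\varphi_{i,e}\ge0$ for $i\ne e$, which may depend on the past, with $\varphi_{i,e}=0$ if $i$ meets $e$. A pick has two steps.
\begin{itemize}
\item In the \emph{raw move}, $x_e$ becomes $1$ and every other $x_i$ is multiplied by $\varphi_{i,e}$. Let $d_{i,e}$ be the change of $x_i$, and let $\sigma_e(u)=-\sum_{i\ni u}d_{i,e}$. The item $e$ and its nodes are removed, and $e$ keeps weight $1$ forever.
\item In the \emph{correction}, each remaining weight $x_i$ is multiplied by $1+\psi_e(i)$. Here $\psi_e$ is the function on the nodes that vanishes on $e$ and restores the total weight at every other node.
\end{itemize}
Between picks, each $x_i$ follows the drift that makes it a martingale. This drift also preserves the totals. (Our rule will be locally Lipschitz in the state, so the process is well defined while the corrections are.) The \emph{raw weight} $y_i$ ignores the corrections: it starts at $x_i(0)$, is multiplied by $\varphi_{i,e}$ at a pick, and between picks satisfies
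\[
(\log y_i)'=\sum_{e\ne i}x_e(1-\varphi_{i,e})-(1-x_i)\one[i\text{ is active}].
\]

\begin{definition}
Suppose that some unit nodes are declared \emph{grounded}. A weighting is \emph{stable} if
\begin{itemize}
\item the total weight at each unit node is in $[1/2,2]$, and $m_z\ge1/\varepsilon$ for each counter $z$,
\item an item with at least two unit nodes has weight at most $\varepsilon$, and at most $\varepsilon m_u$ for each of its grounded nodes $u$, and
\item no item of positive weight has two unit nodes that are not grounded.
\end{itemize}
A function $\sigma$ on the nodes is \emph{small} if $\sum_u|\sigma(u)|\le3\Gamma$, $|\sigma(u)|\le\varepsilon$ at unit nodes, and $|\sigma(u)|\le\varepsilon m_u$ at grounded nodes. A state of the process is \emph{regular} if its weighting is stable and
\begin{itemize}
\item[(R1)] after each possible raw move, the weighting is stable and $\sigma_e$ is small,
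\item[(R2)] $\sum_i|d_{i,e}|\le\Gamma$ for each possible pick $e$, and $\sum_ex_e|d_{i,e}|\le\Gamma x_i$ for each item $i$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem-round}
In a regular state, the corrections exist and satisfy $|\psi_e(i)|\le\Gamma^5\varepsilon$ and $\sum_ex_e\psi_e(i)^2\le\Gamma^5\varepsilon$ for every item $i$. With probability $1-n^{-\omega(1)}$, all unpicked items satisfy $x_i=(1\pm\theta^2)y_i$ up to and including the first time at which the state is not regular.
\end{lemma}
\begin{proof}
For a stable weighting, let $Q=\sum_ix_i\one_i\one_i^{\mathsf T}$ and $\En(g)=g^{\mathsf T}Qg=\sum_ix_ig(i)^2$. We claim that
\begin{equation}\label{eq-energy}
|\langle\sigma,g\rangle|=O(\Gamma)\sqrt{\varepsilon\En(g)}\qquad\text{for every small $\sigma$ and every $g$.}
\end{equation}
At a counter we have $|g(z)|\le\sqrt{\varepsilon\En(g)}$. At a grounded node, $|g(u)|$ is therefore at most $\sqrt{\varepsilon\En(g)}$ plus the weighted average of $|g(i)|$ over the loops $i$ at $u$. Since $\sum\sigma(u)^2/m_u\le3\Gamma\varepsilon$, the Cauchy--Schwarz inequality bounds the contribution of these nodes as required. At any other unit node, use
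\[
|g(u)|\le2\sum_{i\ni u}x_i\Bigl(|g(i)|+\sum_{u'\in i\setminus\{u\}}|g(u')|\Bigr).
\]
Each item occurs for at most one such $u$, so the terms $|g(i)|$ contribute $O(\sqrt{\Gamma\varepsilon\En(g)})$. The nodes $u'$ are grounded or counters. Their coefficients sum to $O(\Gamma)$, and a grounded $u'$ has coefficient $O(\Gamma\varepsilon m_{u'})$, so the previous argument applies to them. This proves \eqref{eq-energy}.

For a unit node $u$, let $N_u$ be the column of $Q$ at $u$ with its diagonal entry replaced by $0$. This vector is small. If $Qg=0$, then $g$ vanishes at the counters, and $\langle N_u,g\rangle=0$ by \eqref{eq-energy}, whence $g(u)=0$. So $Q$ is invertible.

Let $Q'$, $\En'$ and $N'_u$ refer to the weighting after the raw move of $e$. Then $\psi=\psi_e$ is the solution of $Q'\psi=\sigma_e$. As $\En'(\psi)=\langle\sigma_e,\psi\rangle$, we get $\En'(\psi)=O(\Gamma^2\varepsilon)$. Consequently $\psi(u)=O(\Gamma^2\varepsilon)$ at every node: for a unit node, use $Q'_{uu}\psi(u)=\sigma_e(u)-\langle N'_u,\psi\rangle$ and \eqref{eq-energy}.

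The whole pick changes $x_i$ by $x_i\psi(i)+\tilde d_i$, where $\tilde d_i=d_{i,e}(1+\psi(i))$. It preserves the total at every node, including the nodes of $e$. Hence, for the matrix $Q$ \emph{before} the pick,
\[
Q\psi=-\sum_i\tilde d_i\one_i .
\]
Fix a unit node $u$ and let $g=-Q^{-1}N_u$, which does not depend on $e$. Then $Q^{-1}\one_u=\one_u+g$, and $\En(g)=O(\Gamma^2\varepsilon)$ by \eqref{eq-energy}. For $e\not\ni u$ we obtain
\[
-\psi_e(u)=\sum_{i\ni u}\tilde d_i+\sum_i\tilde d_i\,g(i).
\]
The first sum equals $-\sigma_e(u)+O(\Gamma^3\varepsilon)=O(\Gamma^3\varepsilon)$, and its size is also at most $2\sum_{i\ni u}|d_{i,e}|$. The square of the second sum is at most $4\Gamma\sum_i|d_{i,e}|g(i)^2$. Summing with the weights $x_e$ and using (R2) gives $\sum_ex_e\psi_e(u)^2=O(\Gamma^4\varepsilon)$. For a counter $z$, take $g=Q^{-1}\one_z$. Then $\En(g)=g(z)\le\varepsilon$, and only the second sum is present. This proves the first statement.

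Finally, while $x_i>0$, the process $\log(x_i/y_i)$ has jumps $\log(1+\psi_e(i))$ and drift $-\sum_{e\ne i}x_e\varphi_{i,e}\psi_e(i)$. By (R2) and the first statement, this drift compensates the jumps up to $O(\Gamma^6\varepsilon)$ per unit of time. Freedman's inequality finishes the proof.
\end{proof}

\section{Clusters of a correspondence assignment}\label{sec-clusters}

Fix a vertex $v$ of degree $\Delta$ and a full assignment. Neighborhoods are taken in $H_v$. A closed neighborhood $N[c]$ contains exactly one color of each edge at $v$, and the closed neighborhoods of the colors of one edge partition $V(H_v)$. Let $\delta(c)\Delta^2$ be the number of edges leaving $N[c]$. This is also the number of ordered pairs of distinct non-adjacent colors in $N(c)$. For a set $a$ of colors, let $\alpha(c,a)=|N[c]\cap a|/\Delta$.

\begin{lemma}\label{lem-clusters}
There are disjoint sets of colors, called \emph{clusters}, with the following properties.
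\begin{itemize}
\item[(a)] A cluster $a$ has at least $(1-\delta_2^9)\Delta$ colors, no two of the same edge, and at most $\delta_2^9\Delta^2$ edges leave it. Moreover, $\alpha(c,a)\ge1-2\delta_1$ for $c\in a$, and $\alpha(c,a)\le1-\delta_1/2$ for $c\notin a$.
\item[(b)] A color $c$ in no cluster has $\delta(c)>\delta_3$.
\item[(c)] For every $c$, the values $\alpha(c,a)$ that are at most $1/2$ sum to at most $3\delta(c)$. If $1/2<\alpha(c,a)\le1-\delta_2$, then $\delta(c)\ge(1-\alpha(c,a))/3$.
\end{itemize}
\end{lemma}
\begin{proof}
For each $c_0$ with $\delta(c_0)\le\delta_3$, consider the set $a=\{c:\alpha(c,N[c_0])\ge1-\delta_1\}$. It has at most one color of each edge, and it misses at most $\delta_3\Delta/\delta_1$ colors of $N[c_0]$. Thus it differs from $N[c_0]$ in at most $2\delta_3\Delta/\delta_1$ colors, which gives (a). Take a maximal disjoint family of these sets.

By (a), a cluster contains at most $\delta_2^9\Delta^2$ non-adjacent pairs. Counting the edges from $a\cap N[c]$ to $a\setminus N[c]$ gives $\delta(c)\ge\alpha(1-\alpha)-2\delta_2^9$ for $\alpha=\alpha(c,a)$. This implies the second part of (c). The first part holds because each color of $a\cap N[c]$ has at least $\Delta/3$ neighbors outside $N[c]$ when $\alpha\le1/2$. If $\delta(c)\le\delta_3$, then the set defined by $c$ meets some cluster $a$, so $\alpha(c,a)\ge1-3\delta_1$. By (c) we have $\alpha(c,a)>1-\delta_2$, and so $c\in a$. This proves (b).
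\end{proof}

A color is a \emph{member} if it lies in a cluster, and \emph{sparse} otherwise. For $c\in a$, let
\[
\out(c)=1-\alpha(c,a),\qquad \eta(c)=L^2\out(c)+\delta_1^3,
\]
and call $c$ \emph{pure} if $\out(c)\le\delta_2$. For sparse $c$, let $\eta(c)=0$. A color $c\notin a$ \emph{threatens} $a$ if $\alpha(c,a)\ge\delta_2$. A cluster has at most $\delta_2^8\Delta$ members that are not pure. It is threatened by at most $\delta_2^8\Delta$ colors, at most $1/\delta_2$ of them on one edge. Two colors are \emph{compatible} if they are non-adjacent, they share no cluster, and whenever one threatens a cluster $a$, the other lies in $a$ or has $\alpha(\cdot,a)\le\delta_2^3$.

\begin{lemma}\label{lem-impure}
Suppose that $c$ is not pure. Then $\delta(c)\ge\delta_3$, and
\begin{itemize}
\item[(a)] $\sum_{c'\in N(c)}\delta(c')\le3\delta(c)\Delta$,
\item[(b)] if $c$ is sparse, then $\eta(N(c))=O(L^2\delta_1\delta(c)\Delta)$ and $\sum_a\alpha(c,a)=O(\delta(c)/\delta_1)$,
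\item[(c)] $N(c)$ contains at least $\delta(c)\Delta^2/4$ compatible pairs.
\end{itemize}
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{lem-clusters}. For (a), sum the inequality $\delta(c')\le\delta(c)+2|N[c']\setminus N[c]|/\Delta$.

Call $a$ \emph{near} if $\alpha(c,a)>1/2$. There is at most one near cluster. If it exists, then $\delta(c)\ge\delta_2/3$, and even $\delta(c)\ge\delta_1/6$ when $c$ is sparse. The other clusters have at most $3\delta(c)\Delta$ members in $N[c]$, each with $\eta\le3L^2\delta_1$, and the near cluster has $\eta(a)\le2\delta_1^3\Delta$. This gives (b).

For (c), start with the $\delta(c)\Delta^2/2$ non-adjacent pairs. The same counts show that $O(\delta_1\delta(c)\Delta^2)$ of them lie within a cluster. At most $4\delta(c)\Delta/\delta_2$ colors of $N(c)$ threaten some cluster. Indeed, this is trivial if there is a near cluster; otherwise, the colors of $N(c)$ have at most $4\delta(c)\Delta^2$ adjacencies to members in total. A color threatens at most $1/\delta_2$ clusters $a$, and for each of them at most $\delta_2^6\Delta$ outside colors have $\alpha(\cdot,a)>\delta_2^3$. Hence at most $4\delta_2^4\delta(c)\Delta^2$ further pairs are lost.
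\end{proof}

\section{The main result}

We prove the following statement.

\begin{theorem}\label{thm-reg}
Let $G$ be a $\Delta$-regular graph with $n$ vertices, where $n$ is large and $\Delta\ge s^2$. Every full $k$-correspondence assignment for the edges of $G$ with $k=\Delta+s$ has a coloring.
\end{theorem}

This implies Theorem~\ref{thm-main}. To make a graph regular, take $2\Delta$ copies of it and place a $(\Delta-\deg v)$-regular graph on the copies of each vertex $v$. The result has at most $2n^2$ vertices. Then extend all matchings to perfect ones. If $\Delta<s^2$ or $n$ is bounded, the greedy bound $2\Delta-1$ suffices.

\subsection{The process}

Let $\mu_j=2^{-j}k$ and $q_j=K/\mu_j$, and choose $J$ with $s\le\mu_J<2s$. Partition the vertices independently into two sets $A$ and $B$. A vertex goes to $B$ with probability $1/2$. It goes to $A$ and receives \emph{level} $j$ with probability $2^{-j-1}$ for $1\le j<J$, and $2^{-J}$ for $j=J$. An edge between $A$ and $B$ has the level of its end in $A$, all other edges have level $0$, and a color has the level of its edge. By the inequalities of Chernoff and McDiarmid, we can fix an outcome with the following properties.
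\begin{itemize}
\item[(L1)] Each vertex has $(1/2\pm\theta)\Delta$ edges of level $0$. Each vertex of $B$ has $\Theta(\mu_j)$ edges of each level $j$.
\item[(L2)] For any polynomially many functions from the edges at a vertex to $[0,\Gamma]$, fixed in advance, the average over each non-empty level is within $\theta^2$ of the overall average. We use this only for functions defined by $H_v$ and its clusters.
\item[(L3)] If $c$ is not pure at $v$, then at least a fifth of the edges of $H_v$ leaving $N[c]$, and a fifth of the compatible pairs in $N(c)$, have both colors of level $0$.
\end{itemize}
An edge of positive level is \emph{tight} if at least $0.99k$ of its colors are pure at its end in $A$, and \emph{loose} otherwise. We write $q=q_j$ when the level is clear.

\paragraph{The system.}
The unit nodes are the edges of $G$ and the clusters at all vertices. Each $v\in A$ has two counters $z_v$ and $z'_v$, each with a singleton item of weight $K$. The other items are as follows.
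\begin{itemize}
\item Each color $c$ of an edge $f$ is an item, containing $f$ and the clusters of $c$ at the ends of $f$, where these exist. Its weight is $1/k$ minus a \emph{reduction}. Level $0$ has no reductions. For an edge of positive level, a total reduction $q$ is split equally among all its colors if it is loose, and among the colors that are members at its end in $A$ if it is tight.
\item An edge of positive level has a loop of weight $q$. If the edge is tight, this loop also contains $z_v$, where $v$ is its end in $A$.
\item Let $f=vw$ with $v\in A$ and $w\in B$. If $f$ is loose, each of its colors has a \emph{ticket}. If $f$ is tight, each color that is pure at $v$ has one. A ticket is an item containing only the cluster of its color at $w$, if any. Its weight is $\Lambda q/k$, where $\Lambda=\delta_3^{-3}$ for loose edges and $\Lambda=\delta_2^{-1/2}$ for tight edges.
\item A cluster $a$ at $v\in A$ has a \emph{main loop} $\{a,z'_v\}$. Its weight is $K/(100k)$ plus the reductions of the colors of $a$, and so lies between $0.499q$ and $0.515q$.
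\item Each cluster $a$ has a loop $\{a\}$ that brings its total to $1$. This loop has weight at least $s/(2k)$, since the tickets at a cluster weigh $O(L\delta_3^{-3}K/k)$.
\end{itemize}
Let $T=20L$ and $t_j=jT$. The colors of level $j$ become active at time $t_j$. Their tickets become active at time $t_{j+1}$ for tight edges and $t_{j+1}+1$ for loose edges. Nothing else is ever active, and we stop at time $t_{J+1}+2$.

Picking a color assigns it to its edge, and this pick \emph{acts} at both ends. Picking a ticket acts only at the end in $B$. It reserves the color there, in case it is needed for an edge left uncolored.

\paragraph{Notation.}
A pick acting at $v$ will define a factor $\varphi_v(c)$ for each color $c$ at $v$ and a factor $r_a$ for each cluster $a$ at $v$. For other picks these factors are $1$. The \emph{compensated product} of such factors is the martingale that starts at $1$, is multiplied by the factor at each pick, and has logarithmic derivative $\sum_ex_e(1-\text{factor})$ between picks. Let $Y_v(c)$ and $R_a$ be the compensated products of $\varphi_v(c)$ and $r_a$. Let $Y_f$ be that of the factor which is $0$ when $f$ gets colored and $1$ otherwise.

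For an edge $f$ of level $j$, put $t_f=t_j$ and $\tau_f=(t-t_f)^+$. Let $p_v^0=q/4$ for $v\in A$, and $p^0_v=s/(2k)$ for $v\in B$. Define
\[
p_v(t)=p^0_v+\frac1k\sum_{f\ni v}e^{-\tau_f},\qquad \nu_v=-\frac{p_v'}{p_v},\qquad \bar\gamma_f=\frac{e^{-\tau_f}}{k\,p_v(\max(t,t_f))}.
\]
Thus $p_v$ is the nominal fraction of unused colors at $v$. We have $p_v(0)\approx1$, $0\le\nu_v\le1$ and $\int\nu_v\le2L$. The numbers $\bar\gamma_f$ at $v$ are non-increasing in time. They sum to at most $1$ over each level, and to $\nu_v$ over the active levels. For a color $c$ of $f=vw$, let
\[
\omega_v(c)=p_vY_v(c),\qquad \gamma_v(c)=\bar\gamma_fY_fY_w(c).
\]
We call $\gamma_v(c)$ the \emph{mass} of $c$ at $v$. It is a normalized weight that ignores the conflicts at $v$. We omit the subscript $v$ when it is clear.

\paragraph{The rule.}
Consider a pick that acts at $v$ with color $c^*$. It \emph{hits} all remaining clusters that $c^*$ threatens. The \emph{basic factor} $\varphi^0(c)$ is $0$ if $c\in N[c^*]$ or $c$ shares a cluster with $c^*$. Otherwise it is the \emph{penalty}
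\[
\varphi^0(c)=\Bigl(1-\frac1{\delta_2}\sum_{a\text{ hit by }c^*,\ c\notin a}\bigl(\alpha(c,a)+\gamma(N(c)\cap a)\bigr)\Bigr)^+ .
\]
A hit eliminates all colors that threaten the cluster, so a cluster is hit at most once. Let $\Phi(c)$ be the product of all basic factors of $c$ so far. We set $\varphi_v(c)=\varphi^0(c)$, with two modifications.

\emph{Rescaling.} If $c^*\in a$, then $r_a=0$. For any other remaining cluster $a$, let $\ell_a$ be the weight that the colors and tickets containing the node $a$ would lose if multiplied by their basic factors, and let $r_a=1/(1-\ell_a)$. For $c\in a$ we set $\varphi_v(c)=r_a\varphi^0(c)$.

\emph{Rewards.} Suppose that $t\le\zeta$ and that $c$ is sparse at $v$ and has positive level. With $c'$ and $c''$ ranging over colors of level $0$, define
\[
\kappa(c,c'')=\sum_{c'\in N(c)\cap N(c'')}\gamma(c')\Phi(c'),\qquad \beta(c)=\sum_{c''\notin N[c]}\gamma(c'')\omega(c'')\kappa(c,c'').
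\]
Let $\rho(c,c^*)$ be the amount by which $\beta(c)$ would fall if all values of $\Phi$ and $\omega$ were multiplied by the basic factors of this pick. We set
\[
\varphi_v(c)=\varphi^0(c)\exp\bigl(\zeta\kappa(c,c^*)-\zeta^2\rho(c,c^*)\bigr).
\]
Thus $c$ is rewarded when its neighbors are eliminated, and the compensation lowers its weight when they are not. The term $\rho$ covers the outcomes in which the chance of a reward disappears.

In the raw move, each color is multiplied by its factors at both ends, and the inactive loops $\{a\}$ and $\{a,z'_v\}$ are multiplied by $r_a$. A ticket is multiplied by the factor of its color at the end in $B$, and also at the end in $A$ if its edge is tight. When an edge gets colored, its other colors, its loop and its tickets get factor $0$. All remaining factors are $1$.

\subsection{Analysis of the process}

Until time $T$, all unit nodes except the edges of level $0$ are grounded. Afterwards, all unit nodes except the clusters at vertices of $B$ are grounded. An uncolored edge of level $0$ gets colored at rate $1$, so with probability $1-o(1)$ none is left at time $T$. We assume this, and we ignore the colors of level $0$ after that time. We will maintain the following invariants at every vertex.
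\begin{itemize}
\item[(I1)] A member $c$ has $\omega(c)\le1+\eta(c)$ if its cluster has not been hit, and $\omega(c)\le4/\delta_1$ in any case.
\item[(I2)] A sparse color of level $0$ has $\omega(c)\le1+L^3\delta_1\delta(c)p^{-10}$. A sparse color of positive level has $\omega(c)\le2$, and $\omega(c)\le1$ from time $T$ on.
\item[(I3)] Every possible pick has $r_a=O(1/\delta_1)$, and $r_a\le2$ unless it hits $a$. If $Y_v(c)>0$, then $\sum_ex_e|\varphi_v(c)-1|=O(1)$.
\end{itemize}

Lemmas~\ref{lem-size}--\ref{lem-sparse} are proved together. Stop the process when an invariant, or a conclusion of one of these lemmas or of Lemma~\ref{lem-round}, first fails. Every concentration estimate is applied to the stopped process. It only needs crude bounds on the state before each jump, so it remains valid at the stopping time. From these estimates and from integrals over earlier times, we recover (I1) and (I2) with room to spare, and the other conclusions follow from them. Hence, with probability $1-o(1)$, the process is never stopped.

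\begin{lemma}\label{lem-size}
\begin{itemize}
\item[(a)] Let $\xi\ge0$ satisfy $\xi(N[c])\le1$ and $\xi(a)\le1$ for all colors and clusters at $v$. For each pick, $\sum_c\xi(c)|\varphi_v(c)-1|$ and $\sum_a|r_a-1|$ are at most $\delta_2^{-3}$. For fixed $c$, the sum of $|\varphi_v(c)-1|$ over the possible picks on one edge is also at most $\delta_2^{-3}$.
\item[(b)] An unpicked color $c$ of $f=vw$ has weight $\approx Y_fY_v(c)Y_w(c)e^{-\tau_f}/k$. This expression is at most $\gamma_v(c)\omega_v(c)$, with equality if $c$ is active. If $v\in A$, an unpicked ticket of $c$ that has been active for time $\tau$ has weight $\approx(\Lambda q/k)Y_fZ\,Y_w(c)e^{-\tau}$, where $Z=Y_v(c)$ if $f$ is tight and $Z=1$ otherwise. The other items have $\approx$ their initial weight times $Y_f$, $R_a$ or $1$, for items at an edge, at a cluster, or at a counter alone.
\item[(c)] All masses, and the weights of all unpicked colors and tickets, are at most $\Gamma/K$. Such an item containing a grounded node $u$ has weight at most $\Gamma/K$ times the weight of the loops at $u$ that are neither colors nor tickets.
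\end{itemize}
\end{lemma}
\begin{proof}
(a) A pick hits at most $1/\delta_2$ clusters, and
\[
\sum_c\xi(c)\bigl(\alpha(c,a)+\gamma(N(c)\cap a)\bigr)\le1+\gamma(a)=O(L)
\]
by \eqref{eq-mass} below. Hence $\sum_c\xi(c)(1-\varphi^0(c))=O(L\delta_2^{-2})$. After division by $O(L/\delta_1)$, we may take for $\xi$ the function $\gamma$, the function $\gamma\omega$, or the weights that define $\ell_a$. This bounds $\sum_a\ell_a$ and $\sum_c\xi(c)\rho(c,c^*)$ by $O(L^3\delta_1^{-1}\delta_2^{-2})$. Also $r_a-1=O(\ell_a/\delta_1)$ for $a\not\ni c^*$, and $\sum_c\xi(c)\kappa(c,c^*)\le\gamma(N(c^*))=O(L)$. The first claim follows. For the second, at most $1/\delta_2$ colors of an edge threaten a given cluster, so the values $1-\varphi^0(c)$ again sum to $O(L\delta_2^{-2})$. The terms $\ell_a$, $\rho$ and $\kappa$ are then bounded in the same way.

(b) Since $G$ is simple, only picks on $f$ change two of $Y_f$, $Y_v(c)$ and $Y_w(c)$ at once. By (a) and (c), they contribute at most $\varepsilon^2$ to the logarithmic derivatives of $Y_v(c)$ and $Y_w(c)$. So the claim follows from Lemma~\ref{lem-round}. For the same reason, any product of these three processes is a martingale up to a relative drift $O(\varepsilon)$.

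(c) For $t\le T$ we have $p\ge1/3$ everywhere. A color or ticket then weighs $O(\delta_1^{-2}/k)$, and $O(R_a/(\delta_1k))$ if it contains $a$, which suffices. Now let $f=vw$ have level $j\ge1$, with $v\in A$. Loops weigh at most $1$, and $Y_v(c)\le2R_a$ for $c\in a$ by \eqref{eq-S} below. Together with (L1), this gives
\begin{equation}\label{eq-size}
qY_f=O(1),\qquad qZ=O(1),\qquad Y_w(c)=O\Bigl(\frac k{\delta_1\mu_j}\Bigr)\qquad\text{for }t\le t_{j+2}.
\end{equation}
Moreover, $Y_fe^{-\tau_f}\le1$ and $Y_v(c)e^{-\tau_f}=O(1/\delta_1)$. Therefore $x_c=O(\delta_1^{-2})\min(qY_f,qY_v(c))/K$. The loop of $f$ weighs $\approx qY_f$, and the main loop of the cluster of $c$ at $v$ weighs $\Omega(qY_v(c))$, as required. The same bounds handle masses and tickets. For $t\ge t_{j+2}$, the exponential factors make all these quantities smaller than $n^{-10}$, whereas the loops weigh $\Omega(1/k)$.
\end{proof}

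Part (a) applies in particular to the indicator function of the colors of one edge. Next we show that masses behave as expected.

\begin{lemma}\label{lem-mass}
Let $E$ be the set of edges of one level at $v$, and let $\bar\gamma$ be their common value of $\bar\gamma_f$. Let $\xi_t$ map their colors to $[0,1]$, sum to at most $\Gamma$ on each edge, and change only at picks acting at $v$. Then
\[
\sum_c\xi_t(c)\gamma(c)=\bar\gamma(t)\sum_c\Bigl(\xi_0(c)+\int_0^t\frac{\gamma(c)}{\bar\gamma}\,d\xi(c)\Bigr)\pm\theta^2,
\]
where the integrand is evaluated just after the pick. If $v\in A$ and $E$ has level $j\ge1$, the same holds until time $t_{j+2}$ with $\bar\gamma$ replaced by $1/k$ and $\gamma(c)$ by $Y_fY_w(c)/k$.
\end{lemma}
\begin{proof}
A pick changes the masses on at most two edges at $v$. By Lemma~\ref{lem-size}, the resulting jump of the sum is at most $\varepsilon$. By (I3), the absolute values of these jumps accumulate at rate $O(\Gamma)$. So their compensated sum $M$ satisfies $|M|\le\theta^3$. The difference $X$ of the two sides satisfies $dX=(\log\bar\gamma)'X\,dt+dM+O(\Gamma\varepsilon)\,dt$. As $\bar\gamma$ is non-increasing, $|X|\le2\sup|M|+O(L^2\Gamma\varepsilon)$. The last statement follows in the same way from \eqref{eq-size}.
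\end{proof}

In words, mass that enters or leaves a set of colors is accounted for by its value at that moment, scaled by the later decay of $\bar\gamma$. If $\xi$ is a fixed function on all colors at $v$ and $\bar\xi=\Delta^{-1}\sum_c\xi(c)$, then by (L2) its mass on $E$ is $\bar\xi|E|\bar\gamma\pm2\theta^2$. Hence
\begin{equation}\label{eq-mass}
\sum_{c\text{ active}}\xi(c)\gamma(c)=\nu\bar\xi\pm\theta,\qquad \sum_c\xi(c)\gamma(c)\le O(L)\bar\xi+\theta .
\end{equation}

The same martingale argument gives two facts about tickets. Let $w\in B$. For a ticket with activation time $t^\circ$, apply it to $(\Lambda q/k)Y_fZe^{-\tau}/p_w(\max(t,t^\circ))$. These terms are at most $\Gamma/K$, and $\Gamma\Lambda q\le\theta^3$. It follows that the tickets of any fixed set of colors at $w$, with at most $\Gamma$ colors on each edge, weigh at most $\theta$ in total. Secondly, for an edge of level $j$, the averages of $ZY_w(c)$ and of $Y_w(c)$ over the colors with tickets stay within $\theta$ of $1$ until time $t_{j+2}$. So the tickets of one edge weigh $O(\Lambda)$.

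\begin{lemma}\label{lem-regular}
The state is regular.
\end{lemma}
\begin{proof}
At a vertex where the pick acts, rescaling restores the total at each remaining cluster, except for the color and the ticket on the picked edge. At any other cluster, the raw move changes at most two colors and two tickets. At a remaining edge, Lemma~\ref{lem-size}(a) applies. Thus, at every remaining unit node $u$, the value $|\sigma_e(u)|$ is $O(\delta_2^{-3})$ times the largest weight of a color or ticket at $u$. The other loops at $u$ do not decrease, and all factors are $O(1/\delta_1)$. So Lemma~\ref{lem-size}(c) gives stability and the pointwise bounds in (R1).

For (R2), apply Lemma~\ref{lem-size}(a) to the weights of the colors and tickets at each end of the picked edge. On a cluster or a closed neighborhood, these weigh $O(\delta_3^{-3})$, by Lemma~\ref{lem-mass} and \eqref{eq-size}. The items of the picked edge weigh $O(\delta_3^{-3})$ as well. Hence $\sum_i|d_{i,e}|\le\Gamma$, and $\sum_u|\sigma_e(u)|\le3\Gamma$. The second part of (R2) follows from (I3).
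\end{proof}

Before restoring the invariants, let us estimate some rates. By \eqref{eq-mass}, (I1) and (I2), a cluster is hit at rate at most $\delta_2^7$. So the penalties contribute at most
\[
\delta_2^6\Bigl(O(L)\sum_{a\not\ni c}\alpha(c,a)+\theta\Bigr)
\]
to $\sum_ex_e(1-\varphi^0(c))$. This is at most $\delta_2^4$, and at most $\delta_2^4\delta(c)$ if $c$ is sparse.

Let $\chi(c)$ be the sum of $\gamma(N(c)\cap a)$ over the clusters $a\not\ni c$ hit so far, each term taken at the time of the hit. By Lemma~\ref{lem-mass}, the neighbors of $c$ in these clusters have mass at most $\chi(c)+\theta$, so they are picked at rate $O((\chi(c)+\theta)/\delta_1)$. While $Y_v(c)>0$, every increment of $\chi(c)$ is less than $\delta_2$, and Observation~\ref{obs-conc}(b) gives $\chi(c)\le3L^2\delta_2$. All other neighbors outside the cluster of $c$ have $\omega\le2$. Therefore, if $Y_v(c)>0$, then
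\begin{equation}\label{eq-rate}
\sum_ex_e(1-\varphi^0(c))=O(1),\qquad \sum_{e:\ c^*\notin a}x_e(1-\varphi^0(c))=O(\nu\out(c)+\delta_1^8)\quad\text{if }c\in a.
\end{equation}

\begin{lemma}\label{lem-members}
The invariants {\rm(I1)} and {\rm(I3)} are maintained.
\end{lemma}
\begin{proof}
Fix a remaining cluster $a$. For $c\in a$, let $S(c)=Y_v(c)/R_a$. This ratio is multiplied by $\varphi^0(c)$ at picks, and has logarithmic derivative $\sum_ex_er_a(1-\varphi^0(c))\ge0$ between them. By \eqref{eq-rate} and (I3),
\begin{equation}\label{eq-S}
\Phi(c)\le S(c)\le\exp\bigl(O(L\out(c)+L^2\delta_1^8)\bigr)\le1+\eta(c)/2 .
\end{equation}

Let $\alpha_a=\alpha(c^*,a)$ if $a$ has been hit by $c^*$, and $\alpha_a=0$ if it has not been hit. Apply Lemma~\ref{lem-mass} to $\Phi$ restricted to $a$. Apart from the deletion of $N[c^*]\cap a$ by the hit, each pick removes mass $O(L\delta_2)$. Indeed, a color that does not threaten $a$ has fewer than $\delta_2\Delta$ neighbors in it, and a penalty removes at most
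\[
\sum_{c\in a}\gamma(c)\,O(L\out(c)+\theta)/\delta_2=O(L^2\delta_2^8).
\]
By \eqref{eq-rate}, these removals accumulate at rate $O(L\delta_1^8)$, so their total is at most $\delta_1^7$. Hence on each level $E$,
\begin{equation}\label{eq-lower}
\sum_{c\in a\text{ on }E}\Phi(c)\gamma(c)\ge(1-\alpha_a)|E|\bar\gamma-\delta_1^6 .
\end{equation}
This also holds after the basic factors of any possible next pick are applied.

Let $\lambda\ge p^0$ be the initial weight of the loops at $a$ other than tickets. The total weight at $a$ is $1$, so Lemma~\ref{lem-size}(b) gives $R_aV\approx1$, where
\[
V=\lambda+\sum_{c\in a}S(c)\gamma(c)\,p(\max(t,t_f))+O(\theta p).
\]
Here $f$ is the edge of $c$, and the last term accounts for tickets. By \eqref{eq-S} and \eqref{eq-lower},
\[
(1-\alpha_a-\delta_1^5)p+\lambda-p^0\le V\le3p+\lambda .
\]
Thus $pR_a\le1+\delta_1^4$ if $a$ has not been hit. In any case $pR_a\le3/\delta_1$, since $\alpha_a\le1-\delta_1/2$. With \eqref{eq-S}, this gives (I1) with room to spare.

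The lower bound on $V$ survives the basic factors of the next pick, so $1-\ell_a=\Omega(\delta_1)$. If that pick does not hit $a$, then $\ell_a=O(L\delta_2/\delta_1)$. This gives the bounds on $r_a$. By \eqref{eq-rate} and the bound on the rate of hits,
\begin{equation}\label{eq-up}
\sum_ex_e(r_a-1)^+=O(\delta_1).
\end{equation}
Also by \eqref{eq-rate}, we have $\beta(c)=O(1)$ and $\sum_ex_e\rho(c,c^*)=O(\beta(c))$. So rewards contribute $O(\zeta)$ to the sum in (I3), and (I3) follows.
\end{proof}

\begin{lemma}\label{lem-sparse}
The invariant {\rm(I2)} is maintained.
\end{lemma}
\begin{proof}
Let $c$ be sparse at $v$ with $Y_v(c)>0$, and write $\delta=\delta(c)\ge\delta_3$. Let $H$ be the rate of picks that act at $v$ with a color of $N[c]$. Let $D$ be the mass of the active colors $c'\in N(c)$ with $Y_v(c')=0$. The invariants, \eqref{eq-mass} and Lemma~\ref{lem-impure} give
\[
H-\nu\le O(L^2\delta_1\delta)\,\nu+3L^3\delta_1\delta\,\nu p^{-10}\one[t\le T]+O\bigl((\chi(c)+\theta)/\delta_1\bigr)-D .
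\]
By the definition of the compensated product,
\[
\log\omega(c)\le\theta+\int_0^t(H-\nu+\delta_2^4\delta)-\chi(c)/\delta_2+\Psi,
\]
where $\Psi$ is the contribution of rewards and their compensation. Since $\chi(c)$ is non-decreasing and $L^2/\delta_1\ll1/\delta_2$, the term $-\chi(c)/\delta_2$ cancels the integral of $O(\chi(c)/\delta_1)$. Also $\int_0^t\nu p^{-10}\le p^{-10}/10$, and $p\ge1/3$ until time $T$. If $c$ has level $0$, then $\Psi=0$, and we get $\log\omega(c)\le\frac12L^3\delta_1\delta p^{-10}$, as required.

If $c$ has positive level, we get
\begin{equation}\label{eq-sparse}
\log\omega(c)\le O(L^3\delta_1\delta)-\int_0^tD+\Psi .
\end{equation}
Let $U$ and $P$ be the sums of $\kappa(c,c^*)$ and of $\rho(c,c^*)$ over the picks at $v$ until time $\min(t,\zeta)$, and write $\beta=\beta(c)$. We have $\sum_ex_e\varphi^0(c)\kappa(c,c^*)\ge(1-\theta)\beta-O(\delta_2^4\delta)$ and $\sum_ex_e\rho(c,c^*)=O(\beta)$. Using $e^y-1\ge y$, we obtain
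\[
\Psi\le\zeta U-\zeta^2P-\frac\zeta2\int_0^{\min(t,\zeta)}\beta+\delta_2^4\delta .
\]
Each color is counted in $U$ at most once, at the moment it is eliminated. So Lemma~\ref{lem-mass} gives $D\ge U/3-\theta$ for $t\le1$. In particular $U=O(1)$, and $\omega(c)\le1+o(1)$ at all times. For $t\ge1$, the integral of $D$ is at least $U/4-\theta$, which cancels $\zeta U$.

It remains to find a gain in the other terms. By (L3), the initial value of $\beta$ is $\beta_0=\Omega(\delta)$. Apart from the falls counted in $P$, the value $\beta$ decreases only through its continuous drift and through jumps of masses. These jumps have size at most $\varepsilon$, and both effects have relative rate $O(1)$. Thus, by Observation~\ref{obs-conc}(b),
\[
\beta\ge\beta_0-P-O\Bigl(\int_0^\zeta\beta\Bigr)-\theta\qquad\text{throughout }[0,\zeta].
\]
It follows that at time $\zeta$, either $P\ge\beta_0/2$ or $\int_0^\zeta\beta\ge\zeta\beta_0/4$. In both cases, \eqref{eq-sparse} gives $\log\omega(c)\le O(L^3\delta_1\delta)-\zeta^2\beta_0/8<0$ for all $t\ge1$.
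\end{proof}

\subsection{Completing the coloring}

From time $t_{j+1}$ on, the unpicked colors of level $j$ have total weight at most $n^{-10}$. With probability $1-o(1)$ none of them is picked, and we stop the process if one is. All probabilities below refer to outcomes in which the process is not stopped.

Fix $v\in A$ of level $j$. After time $t_{j+1}$ no pick acts at $v$. Each uncolored edge $f$ at $v$ then has a loop of weight at least $1-n^{-10}$, so $qY_f=1\pm2\theta$. We color these edges using their tickets, in two \emph{windows} of length $\zeta$.

The first window starts at time $t_{j+1}$, and its \emph{candidates} are the tickets of the uncolored tight edges at $v$. The second starts at time $t_{j+1}+1$. Call a color $c$ at $v$ \emph{free} if by that time no color of $N(c)$, and no tight ticket of such a color, has been picked. The candidates of the second window are the tickets of the free colors of the uncolored loose edges at $v$.

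Two candidates of the same window \emph{clash} if their colors are adjacent in $H_v$, except that in the first window two colors of one cluster do not clash. A candidate is \emph{accepted} if it is picked during its window and clashes with no candidate accepted earlier.

\begin{lemma}\label{lem-accept}
Condition on the state at the start of a window. If a set of candidates has total weight $w_0$, then the probability that none of them is accepted is at most $\exp(-\zeta w_0/8)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem-mass} and \eqref{eq-size}, the candidates that clash with a given one weigh $O(\Lambda\delta_2)$ in the first window and $O(\Lambda q)$ in the second. Both are less than $1$. Let $w_t$ be the raw weight of the candidates in our set that clash with no accepted candidate. Then $w_t$ decreases at relative rate $O(1)$, by jumps of size $O(1)$. One of these candidates is accepted at rate at least $w_t/2$. If the window ends at time $t'$, then
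\[
\one[\text{none is accepted by time }t]\cdot\exp(-(t'-t)w_t/4)
\]
has relative drift at most $-w_t/2+w_t/4+O(\zeta w_t)\le0$. The claim follows.
\end{proof}

\begin{lemma}\label{lem-tight}
With probability $1-n^{-\omega(1)}$, we can choose an accepted ticket for each uncolored tight edge at $v$, so that their colors lie in distinct clusters at $v$.
\end{lemma}
\begin{proof}
Consider the state at time $t_{j+1}$, and put $h=kq\ge2K$. Let $d$ and $d'$ be the numbers of tight and loose edges at $v$, and let $W$ be the set of uncolored tight edges. We may assume $d>0$, so $v$ has between $0.99k$ and $(1+o(1))k$ clusters. Let $m(a)\le1$ be the weight of the main loop of $a$, which is $0$ if $a$ has been removed, and let $M=\sum_am(a)$.

The total at each counter is preserved, and its singleton item weighs $\approx K$. Hence $|W|\le qd+3\theta K$, and $M$ is within $\theta K$ of its initial value. Each cluster meets at least $d'-\delta_2^9\Delta$ loose edges. Therefore
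\begin{equation}\label{eq-count}
0.49h\le M\le0.52h,\qquad M\ge|W|+K/200+q(0.99d'-\delta_2k)^+ .
\end{equation}

If $f=vw\in W$ has a pure color $c$ in a remaining cluster $a$, let $y(f,a)=S(c)Y_w(c)$. Otherwise let $y(f,a)=0$. The ticket of $c$ weighs $\Theta(\Lambda m(a)y(f,a)/h)$. We write $y(X,Z)$ for the sum of $y$ over a set $X$ of edges and a set $Z$ of clusters. We claim the following.
\begin{itemize}
\item[(F1)] $\sum_am(a)y(f,a)\ge0.9M$ for each $f\in W$.
\item[(F2)] A remaining cluster has $y(W,a)\ge|W|-\delta_1^5h$ if it has not been hit, and $y(W,a)\ge\delta_1h/5-qd'$ if it has.
\item[(F3)] $y(X,Z)\le1.2|X||Z|+\theta h(|X|+|Z|)$ for all $X$ and $Z$.
\item[(F4)] The clusters that have been hit have $\sum m(a)\le\delta_2h$.
\end{itemize}
For (F1), sum $Y_v(c)Y_w(c)$ over the pure colors of $f$, weighted by the initial main loops of their clusters. This sum starts above $0.49h$ and has jumps at most $\varepsilon h$, so Observation~\ref{obs-conc}(a) applies.

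For (F2), repeat the proof of \eqref{eq-lower} for the pure colors of $a$ on tight edges, using the last statement of Lemma~\ref{lem-mass}. If $c^*$ hit $a$, then by (L2) at least $(1/4-o(1))\delta_1k$ colors of $a\setminus N[c^*]$ have positive level.

For (F3), the sum of $Y_w(c)$ over the colors given by fixed sets $X$ and $Z$ is a martingale. It starts at $|X||Z|$ or below, its jumps are at most $\varepsilon h$, and their absolute values have relative rate $O(1)$. By Freedman's inequality, it reaches $1.1|X||Z|+\theta h(|X|+|Z|)/2$ with probability at most $\exp(-L^2(|X|+|Z|))$. Now take a union bound and use \eqref{eq-S}.

For (F4), weight enters the sum at rate $O(\delta_2^7h/\delta_1)$, and afterwards evolves as a martingale up to a factor $1\pm\theta$. All jumps are $O(\delta_2^{-3})\le\varepsilon h$, so Observation~\ref{obs-conc} applies again.

Join $f\in W$ to a cluster $a$ if the corresponding ticket is accepted. We verify Hall's condition for each non-empty $X\subseteq W$. Suppose first that $|X|\le M/2$, and let $Z$ be a set of fewer than $|X|$ clusters. By (F1) and (F3), the tickets from $X$ to clusters outside $Z$ weigh $\Omega(\Lambda|X|)$. By Lemma~\ref{lem-accept} and a union bound over $X$ and $Z$, one of them is accepted.

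Now suppose that $|X|>M/2$. Let $b=|W\setminus X|$ and $g=M-|X|$. By \eqref{eq-count}, we have $b<|W|/2$ and $g\ge b+K/200$. Call a remaining cluster \emph{useful} if $y(X,a)\ge\delta_1^2h$. If $g\ge\delta_1^{3/2}h$, discard the clusters that have been hit; by (F4), this loses weight at most $g/4$. If $g<\delta_1^{3/2}h$, discard nothing; in this case $b$ and $qd'$ are $O(\delta_1^{3/2}h)$ by \eqref{eq-count}. Let $Z$ be the set of remaining clusters that are neither useful nor discarded. In both cases, (F2) gives
\[
y(W\setminus X,a)\ge\max(1.8b,\ \delta_1h/6)\qquad\text{for }a\in Z.
\]
Then (F3) implies $|Z|\le b/4$. Hence the useful clusters have $\sum m(a)\ge|X|+g/2$.

The tickets from $X$ to a useful cluster $a$ weigh at least $8L^5m(a)$. Let $I_a$ indicate that none of them is accepted, and let $N$ be the number of neighbors of $X$. We have $e^{-L^2N}\le\prod_a(e^{-L^2}+I_a)$, where the product is over the useful clusters. Expanding it and applying Lemma~\ref{lem-accept} to each term gives
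\[
\mathbb E\,e^{-L^2N}\le\prod_a\bigl(e^{-L^2}+e^{-L^4m(a)}\bigr)\le\prod_a(1+8e^{-L^2})e^{-L^2m(a)}\le2e^{-L^2(|X|+g/2)}.
\]
For the middle inequality, distinguish whether $m(a)\ge2/L^2$. So $N<|X|$ has probability at most $2e^{-L^2g/2}$. There are at most $n^b$ sets $X$ with a given $b$, and a union bound completes the proof.
\end{proof}

\begin{lemma}\label{lem-loose}
With probability $1-n^{-\omega(1)}$, every uncolored loose edge $f=vw$ has an accepted ticket.
\end{lemma}
\begin{proof}
Recall that picked items keep weight $1$. For a color $c$ of $f$, let $B_1(c)$ be the total weight of the colors in $N(c)$ and of their tight tickets, with the neighborhood taken in $H_v$. Let $B_2(c)$ be the sum of $x_{c'}x_{c''}$ over the compatible pairs of level $0$ in $N(c)$. Define
\[
X_i=\frac1k\sum_cY_w(c)B_i(c)\qquad(i=1,2).
\]
Initially $X_1\le1+\theta$. At least $k/100$ colors of $f$ are not pure, so initially $X_2=\Omega(\delta_3)$ by Lemma~\ref{lem-impure}(c) and (L3). Colors of $N(c)$ are picked at rate $O(1/\delta_1)$, and their tight tickets weigh $O(\delta_2^{-1/2})$. Hence at most $\delta_1^{-2}$ colors of $N(c)$ are ever picked, and $B_1(c)\le\Gamma$.

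We follow $X_1$ and $X_2$ until time $t_{j+1}+1$. The sets $N(c)$ are disjoint, and $Y_w(c)/k\le\Gamma/s$ by \eqref{eq-size}. So by (R2) and Lemma~\ref{lem-size}(a), a raw move changes $X_i$ by at most $\varepsilon$, and the absolute changes accumulate at rate $O(\Gamma^5)$. By Lemma~\ref{lem-round} and the Cauchy--Schwarz inequality, the corrections contribute jumps and variance rate at most $\theta^8$. Thus each $X_i$ stays within $\theta^2$ of its initial value plus its accumulated drift.

All weights and all $Y_w(c)$ are martingales, so drift arises only from simultaneous jumps. Picks on $f$ have total rate at most $1$. Any other pick acting at $w$ changes raw weights on at most one edge at $v$. Hence the jumps simultaneous with those of $Y_w(c)$ contribute at most $\theta^2$ per unit of time. It follows that $X_1\le1+2\theta$.

For $X_2$, we must also consider picks at which one color of a compatible pair gains weight and the other loses weight. If one color is picked, the other loses a fraction $O(L\delta_2)$, by compatibility. Colors of level $0$ receive no rewards, so any other gain comes from rescaling or from a correction. By \eqref{eq-up} and Lemma~\ref{lem-round}, the drift of $X_2$ is therefore at least $-O(\delta_1)X_2-\theta^2$. So $X_2=\Omega(\delta_3)$ throughout.

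At time $t_{j+1}+1$, suppose that $b$ of the items counted in $B_1(c)$ have been picked. Then $B_1(c)\ge b$. All colors of level $0$ now have weight $0$ or $1$, so $B_2(c)\le\delta_1^{-2}(b-1)^+$. Consequently,
\[
\one[c\text{ is free}]\ge1-B_1(c)+\delta_1^2B_2(c).
\]
Multiplying by $Y_w(c)/k$ and summing, we obtain
\[
\frac1k\sum_{c\text{ free}}Y_w(c)\ge1-\theta-X_1+\delta_1^2X_2\ge\delta_3^2 .
\]
If $f$ is uncolored, its candidates therefore weigh at least $\Lambda\delta_3^2/2=1/(2\delta_3)$. Lemma~\ref{lem-accept} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-reg}]
With probability $1-o(1)$, the process is never stopped and Lemmas~\ref{lem-tight} and~\ref{lem-loose} hold at all vertices of $A$. Fix such an outcome. Keep the picked colors, give the uncolored tight edges the colors from Lemma~\ref{lem-tight}, and give each uncolored loose edge the color of an accepted ticket.

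At a vertex of $B$, every color in use comes from a pick that acted there. Such a pick gives weight $0$ to all adjacent colors and their tickets, so there is no conflict. At a vertex of $A$, the same reason excludes conflicts among picked colors, and between picked colors and tight tickets. The chosen tight tickets lie in distinct clusters and do not clash. The chosen loose tickets have free colors and do not clash. Hence we have a coloring.
\end{proof}

\end{document}
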